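\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fd}{\mathcal{F}_{d}}
\newcommand{\Xb}{\bar{X}}
\newcommand{\Yb}{\bar{Y}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GSpin}{{\rm GSpin}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Moduli of $K3$ surfaces in positive characteristic]{On the Kodaira dimension of the moduli of $K3$ surfaces in positive characteristic}
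\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $d_0$ such that the moduli space of polarized $K3$ surfaces of degree $2d$
is of general type in characteristic $p$ whenever $d\geq d_0$ and $p\nmid d$.
This includes the small primes, down to $p=2$, where wild quotient singularities occur.
The same holds for the moduli space of $(1,d)$-polarized abelian surfaces.
We also bound the canonical volume from below, uniformly in $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results}\label{sec:intro}

A basic question about a moduli space is to find its Kodaira dimension.
Over the complex numbers, the moduli space of principally polarized abelian varieties of dimension at least $7$
is of general type by Tai \cite{Ta}, Freitag \cite{Fr} and Mumford \cite{Mu2}.
So is the moduli space of polarized $K3$ surfaces of degree $2d$ with $d>61$, by Gritsenko-Hulek-Sankaran \cite{G-H-S1}.
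These spaces are defined over $\Z$, and the question can be asked for each of their reductions.
In this article we answer it for $K3$ surfaces of large degree.

Let $p$ be a prime and $k=\bar{\mathbb{F}}_p$.
Let $\mathcal{M}_{2d,k}$ be the coarse moduli space of primitively polarized $K3$ surfaces of degree $2d$ over $k$.
When $p\nmid d$, it is an irreducible variety of dimension $19$.
We define plurigenera through the function field, as in \cite{Lu}:
$P_r$ is the dimension of the space of $r$-canonical forms that are regular along every prime divisor of every normal model.
This agrees with the usual plurigenus of a smooth projective model if there is one.
A variety of dimension $n$ is of general type if its canonical volume $\vol=\limsup_r n!P_r/r^n$ is positive.

\begin{theorem}\label{main}
There is a constant $d_0$ such that $\mathcal{M}_{2d,k}$ is of general type for every $d\geq d_0$ and every prime $p\nmid d$.
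\end{theorem}

In particular, these spaces are not separably uniruled.
We do not compute $d_0$, and we do not treat the primes dividing $d$.

Theorem \ref{main} is a case of a result on orthogonal modular varieties.
Let $n\equiv 3$ mod $8$ be positive, let $L_0$ be the even unimodular lattice of signature $(2,n-1)$, and put
\begin{equation*}
L_d=L_0\oplus\langle -2d\rangle .
\end{equation*}
Let $\Dc_d$ be the Hermitian symmetric domain of $L_d$, and $\Gamma_d$ the group of isometries of $L_d$
that preserve $\Dc_d$ and act trivially on $L_d^{\vee}/L_d$.
When $p\nmid d$, the theory of integral canonical models provides a reduction $\Fd$ of $\Gamma_d\backslash\Dc_d$ over $k$ (\S\ref{sec:model}).
We write $V_d$ for the log canonical volume of the complex orbifold $\Gamma_d\backslash\Dc_d$; see \eqref{eqn:Vd}.
It is proportional to the covolume of $\Gamma_d$, and has order of magnitude $d^{(n+1)/2}$ by \cite{G-H-S2}.

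\begin{theorem}\label{general}
Fix $n$ and $0<\varepsilon<1$. There is a constant $d_0$ such that
\begin{equation*}
\vol(\Fd)\geq(1-\varepsilon)V_d
\end{equation*}
for every $d\geq d_0$ and every prime $p\nmid d$. In particular, $\Fd$ is then of general type.
\end{theorem}

When $n=19$, $\Fd$ is birational to $\mathcal{M}_{2d,k}$.
When $n=3$, it is separably dominated by a moduli space of abelian surfaces (\S\ref{ssec:moduli}).

\begin{corollary}\label{abelian}
There is a constant $d_0$ such that the moduli space of $(1,d)$-polarized abelian surfaces over $k$
is of general type for every $d\geq d_0$ and every prime $p\nmid d$.
\end{corollary}

Over $\C$, the first $K3$ moduli spaces of general type were found by Kond\=o \cite{Ko}.
The proof in \cite{G-H-S1} has two parts.
One shows by the Reid-Tai criterion that a suitable compactification has canonical singularities,
and one obtains a cusp form of low weight by restricting Borcherds' form from a domain of dimension $26$.
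A second source of forms, going back to Tai, is to compare the number of modular forms with the number of conditions imposed on them.
For orthogonal groups this was carried out with Hirzebruch-Mumford volumes
by Gritsenko-Hulek-Sankaran \cite{G-H-S3} for the lattices $L_d$, and by Ma \cite{Ma} for general lattices.

In characteristic $p$, the moduli stack was studied by Rizov \cite{Ri},
and its period map and compactification by Madapusi Pera \cite{MP1}, \cite{MP3}.
The difficulty for the Kodaira dimension lies in the singularities.
For $n=19$ the group $\Gamma_d$ contains the Weyl group of $A_{18}$, so it has elements of order $p$ for every $p\leq19$.
For wild quotient singularities the Reid-Tai criterion is not available, and resolutions are not known in general.
Moreover, a fixed locus in characteristic $p$ need not be the reduction of one in characteristic $0$.
Our proof therefore avoids any classification of stabilizers.

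\subsection{Structure of the proof}\label{ssec:outline}

Let $Y$ be the modular variety over $k$ of a neat normal subgroup of $\Gamma_d$ of level prime to $p$,
and $G_d$ the quotient group, so that $\Fd=Y/G_d$.
Let $\Yb$ be a smooth toroidal compactification with boundary $\Delta_Y$. We have
\begin{equation}\label{eqn:Vd}
V_d=(K_{\Yb}+\Delta_Y)^n/|G_d|.
\end{equation}
Put
\begin{equation*}
R_r=H^0(\Yb,r(K_{\Yb}+\Delta_Y)), \qquad B=\Delta_Y\cup\bigcup_{g\neq1}Y^g,
\end{equation*}
where $Y^g$ is the fixed locus of $g\in G_d$.
To each divisorial valuation $w$ of $k(Y)$ we attach in \S\ref{sec:convention} a logarithmic order of vanishing $\ord_w$,
nonnegative on $R_r$, and a number $\delta(w)$.
A $G_d$-invariant form $s\in R_r$ contributes to $P_r(\Fd)$ exactly when $\ord_w(s)\geq r\delta(w)$ for all $w$ centered in $B$.
Our main task is to prove the following.

\begin{theorem}\label{key}
Fix $n$ and an integer $c\geq2$. There is a constant $d_0$ with the following property.
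For every $d\geq d_0$ and every prime $p\nmid d$, we can choose $Y$ so that $G_d$ acts faithfully on $Y$,
and find $r>0$ and a nonzero $s\in R_r$ such that
\begin{equation*}
\ord_w(s)\geq c\,r\,\delta(w)
\end{equation*}
for every divisorial valuation $w$ centered in $B$.
\end{theorem}

Let us deduce Theorem \ref{general}.
Replacing $s$ by the product of its $G_d$-translates, we may assume that it is invariant.
If $t\in R_{(c-1)ra}$ is invariant, the form $s^at$ has index $cra$ and satisfies the above criterion. Hence
\begin{equation*}
P_{cra}(\Fd)\geq\dim R_{(c-1)ra}^{G_d}\qquad(a\geq1).
\end{equation*}
The divisor $K_{\Yb}+\Delta_Y$ is nef and big in characteristic $0$,
so $\dim R_m\geq(1+o(1))|G_d|V_d\,m^n/n!$ by semicontinuity.
In particular it is big over $k$, and for some $m_1$ we can choose $t_1,\dots,t_{|G_d|}\in R_{m_1}$
that are linearly independent over $k(\Fd)$.
The trace pairing $t\mapsto({\rm Tr}(tt_i))_i$ embeds $R_m$ in the sum of $|G_d|$ copies of $R_{m+m_1}^{G_d}$.
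It follows that $\vol(\Fd)\geq(1-1/c)^nV_d$. Taking $c$ large, we obtain Theorem \ref{general}.

For Theorem \ref{key}, we map all the varieties $Y$ to one modular variety $X$ of dimension $n+6$, independent of $d$ (\S\ref{sec:model}).
Such embeddings were used in \cite{G-H-S1} to restrict Borcherds' form, and in \cite{MP2}, \cite{Sh} for arithmetic purposes.
Here they reduce the obstruction for all $d$ to finitely many subschemes of a compactification of $X$.
In \S\ref{sec:wild} we bound $\delta(w)$ by the order of contact of $w$ with these subschemes.

The subschemes are too large for a modular form on $X$ to vanish along them to the required order.
However, $\Gamma_d$ fixes a line in the lattice of $X$.
So $Y$ lifts to the covering $X_b\to X$ that parametrizes lines modulo $\ell^b$, where $\ell\neq p$ is an auxiliary prime.
On this covering only those sheets matter whose line is fixed by an inertia element,
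and their proportion tends to $0$ as $b\to\infty$.
In \S\ref{sec:form} we use this to construct a form on $X_b$, directly in characteristic $p$.
The dimension count is of the kind used in \cite{G-H-S3}, \cite{Ma}, with the proportion of sheets in place of a volume ratio.
In \S\ref{sec:restriction} we choose the map $Y\to X$ so that the form does not vanish on $Y$,
and then remove the dependence of $d_0$ on $p$.

\section{Convention}\label{sec:convention}

Root lattices are negative-definite, and $U$ is the hyperbolic plane.
We write $W$ for the ring of Witt vectors of $k$ and fix an embedding $W\hookrightarrow\C$.
Through \S\ref{ssec:fixed p} we also allow $p=0$. In that case $k=W=\C$ and the condition $p\nmid d$ is empty.
Varieties are over $k$ unless another base is indicated.

Let $F$ be a function field of dimension $n$ over $k$.
A valuation $v$ of $F$ is \textit{divisorial} if its ring $\Oc_v$ is the local ring of a prime divisor on a normal model.
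Since $k$ is perfect, $\Omega_v=\Omega_{\Oc_v/k}$ is free of rank $n$.
An $r$-canonical form is an element of $(\bigwedge^n\Omega_{F/k})^{\otimes r}$.
It is \textit{regular} at $v$ if it lies in $(\bigwedge^n\Omega_v)^{\otimes r}$.
Regularity is preserved by pullback to a finite separable extension,
so the property of being of general type passes to such extensions.

Let $F'/F$ be a finite Galois extension, $w$ a divisorial valuation of $F'$, and $v$ its restriction to $F$.
We normalize $w$ by $w(F^{\times})=\Z$.
Thus its value group is $e^{-1}\Z$, where $e\leq[F':F]$ is the ramification index.
Let $t$ be a uniformizer of $\Oc_w$ and $\eta_w$ a generator of the $\Oc_w$-module $t^{-1}\bigwedge^n\Omega_w$. We put
\begin{equation*}
\ord_w(f\eta_w^{\otimes r})=w(f)\quad(f\in F'), \qquad \delta(w)=\ord_w(\omega_v),
\end{equation*}
where $\omega_v$ generates $\bigwedge^n\Omega_v$.
An $r$-canonical form $s$ of $F$ is then regular at $v$ if and only if $\ord_w(s)\geq r\delta(w)$.
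The number $\delta(w)$ is invariant under the Galois group.

The \textit{wild inertia group} $P$ of $w$ consists of the automorphisms $g$ such that $w(gf/f-1)>0$ for every $f\in F'^{\times}$.
It is a $p$-group, trivial when $p=0$.
The subextension $F'^P/F$ has separable residue extension and ramification index prime to $p$ at $w$ (\cite{Z-S} VI, \S12).
If $P$ is trivial, then $\delta(w)=1$.
Indeed, let $t_v$ be a uniformizer of $\Oc_v$ and let $x_2,\dots,x_n\in\Oc_v$ lift a separating transcendence basis of the residue field.
Then we can take $\omega_v=dt_v\wedge dx_2\wedge\dots\wedge dx_n$ and $\eta_w=t_v^{-1}\omega_v$.

Now let $F'=k(Y)$ and $F=k(Y)^{G_d}$ as in \S\ref{ssec:outline}, with $G_d$ acting faithfully.
A wedge product of $n$ logarithmic differentials $df/f$ has $\ord_w\geq0$ for every $w$.
Hence $R_r$ is the space of forms that are regular on $Y$ and have $\ord_w\geq0$ for every $w$.
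This shows that $G_d$ acts on $R_r$, whether or not it acts on $\Yb$.
If the center of $w$ is not in $B$, then $w$ is unramified over $v$, and invariant elements of $R_r$ are regular at $v$.
This proves the criterion stated in \S\ref{ssec:outline}.

\section{Integral models}\label{sec:model}

We use the following results on Shimura varieties.
Let $M$ be an even lattice of signature $(2,m)$ with $m\geq3$ odd, such that $\det(M)/2$ is prime to $p$.
Then $\GSpin(M)$ is reductive over $\Z_p$, also for $p=2$, and defines a Shimura datum of Hodge type.
Consider connected components of its Shimura varieties at neat levels whose $p$-component is $\GSpin(M)(\Z_p)$.

\begin{theorem}[\cite{Ki}, \cite{K-M}, \cite{MP3}]\label{thm:model}
$(1)$ These components have smooth canonical models over $W$.
Changes of level are finite \'etale.
Prime-to-$p$ Hecke translations, and the morphisms induced by a primitive embedding of two such lattices, extend to the models.

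$(2)$ For a smooth projective admissible cone decomposition, the toroidal compactification has a smooth projective model over $W$,
in which the complement of the canonical model is a relative normal crossing divisor.
The morphisms in $(1)$ extend to these compactifications if the cone decompositions are compatible.
\end{theorem}

Part (1) is due to Kisin for $p>2$ and to Kim-Madapusi Pera for $p=2$. For (2) see \cite{MP3}, Theorem 2 and \S4.1.
By (2) and Zariski's connectedness theorem, each of these models has irreducible special fiber.

\subsection{The ambient variety}\label{ssec:ambient}

We put
\begin{equation*}
\Lambda=L_0\oplus E_7,\qquad N=n+6,\qquad \Gamma=\SO^+(\Lambda),
\end{equation*}
where $+$ means that the domain $\Dc$ of $\Lambda$ is preserved.
The lattice $\Lambda$ has signature $(2,N)$, odd rank, and determinant $\pm2$.
Fix an odd prime $\ell\neq p$ and let $\Gamma(\ell^b)$, $b\geq1$, be the principal congruence subgroups.
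Every element of $\Gamma$ lifts to $\GSpin(\Lambda)(\Z)$ because ${\rm Pic}(\Z)=0$.
The spinor norm of the lift is a positive unit, so ${\rm Spin}(\Lambda)(\Z)\to\Gamma$ is surjective.
It follows that $\Gamma(\ell^b)\backslash\Dc$ is a component of the Shimura variety of principal level $\ell^b$.
We denote its model, and also its special fiber, by $X(\ell^b)$, and put
\begin{equation*}
X=X(\ell),\qquad G=\Gamma/\Gamma(\ell).
\end{equation*}

Let $H$ and $H_1$ be the closures of $\Gamma$ and $\Gamma(\ell)$ in $\SO(\Lambda\otimes\Z_\ell)$.
They are open by strong approximation, and $H/H_1=G$.
The group $H$ acts on $X(\ell^\infty)=\varprojlim X(\ell^b)$, which is a connected $H_1$-torsor over $X$.

The action of $G$ on $X$ is faithful over $k$.
Indeed, the kernel of the action of $H$ on $X(\ell^\infty)$ is normal and meets $H_1$ trivially.
So it centralizes $H_1$ and is trivial.
By connectedness, an element of $G$ acting trivially on $X$ lifts to this kernel.

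We choose a smooth projective toroidal compactification $\Xb$ with $G$-action, and write $\Delta_X=\sum_iD_i$ for its boundary.
After barycentric subdivision of the cones, we may assume that the components $D_i$ are smooth and
\begin{equation}\label{eqn:strict}
gD_i=D_i\quad\text{or}\quad gD_i\cap D_i=\emptyset\qquad(g\in G).
\end{equation}
These properties pass from $\C$ to $k$ because the boundary strata are smooth over $W$.
The line bundle $\Lc=\Oc(K_{\Xb}+\Delta_X)$ is big over $\C$, and hence over $k$.

\subsection{The embeddings}\label{ssec:embedding}

Let $d\geq2$ be prime to $p$, and let $u\in E_7$ be a primitive vector of norm $-2d$.
We identify $L_d$ with $L_0\oplus\Z u\subset\Lambda$, and write $u^\perp$ for the complement of $u$ in $E_7$.
An element $\gamma\in\Gamma_d$ extends to an isometry $\tilde\gamma$ of $\Lambda$ acting trivially on $u^\perp$. This gives an embedding
\begin{equation*}
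j:\Gamma_d\hookrightarrow\Gamma,\qquad j(\gamma)=\det(\gamma)\tilde\gamma,
\end{equation*}
whose image acts on $u^\perp$ by $\pm1$.
Since $\ell$ is odd and $\Gamma$ acts trivially on $\Lambda^\vee/\Lambda$,
the group $\Gamma_d(\ell^b)=j^{-1}(\Gamma(\ell^b))$ is identified with the pointwise stabilizer of $u^\perp$ in $\Gamma(\ell^b)$.
Thus $\Gamma_d(\ell^b)\backslash\Dc_d$ is a component of the Shimura variety of $\GSpin(L_d)$ at the induced level.
We denote its model and its special fiber by $Y(\ell^b)$, and put
\begin{equation*}
Y=Y(\ell),\qquad G_d=\Gamma_d/\Gamma_d(\ell)\subset G,\qquad \Fd=Y/G_d,
\end{equation*}
the quotient being taken over $k$.
Here $\gamma\in\Gamma_d$ acts as a Hecke translation, through a lift of $\det(\gamma)\gamma$ to $\GSpin(L_d)(\Z_{(p)})$.
As changes of level are \'etale, any other neat normal level prime to $p$ gives the same $\Fd$.

We have compatible $\Gamma_d$-equivariant morphisms $Y(\ell^b)\to X(\ell^b)$.
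Choose a smooth projective cone decomposition for $Y$ refining the one induced from $X$.
Then $Y\to X$ extends to $\iota:\Yb\to\Xb$, and
\begin{equation}\label{eqn:pullback}
\iota^*\Lc^{\otimes n}\simeq\Oc(N(K_{\Yb}+\Delta_Y)).
\end{equation}
Indeed, over $\C$ both sides are the $nN$-th power of the canonical extension of the Hodge line bundle \cite{Mu1}.
A line bundle on the smooth projective $W$-scheme $\Yb$ is determined by its geometric generic fiber,
so \eqref{eqn:pullback} holds over $W$ and over $k$.

\subsection{Moduli interpretation}\label{ssec:moduli}

Let $n=19$, and let $\mathcal{M}$ be the smooth locus of the moduli stack of primitively polarized $K3$ surfaces of degree $2d$ over $W$.
It is separated, and dense in each fiber of the moduli stack.
Level structures on the prime-to-$p$ cohomology define a $G_d$-torsor $\mathcal{M}'\to\mathcal{M}$,
whose generic fiber is open in that of $Y$ by the Torelli theorem.
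The period map extends to an \'etale morphism $\mathcal{M}'\to Y$ over $W$.
This is proved in \cite{MP1} for $p>2$, and in the appendix of \cite{K-M}, corrected in \cite{I-K}, for $p=2$.
A separated \'etale morphism that is an open immersion on the generic fiber is an open immersion.
It is $G_d$-equivariant because it is so on the generic fiber.
Therefore $\mathcal{M}_{2d,k}$ is birational to $\Fd$, and Theorem \ref{general} implies Theorem \ref{main}.

When $n=3$, we have $\GSpin(L_d)\simeq{\rm GSp}_4$ over $\Z_{(p)}$, and the canonical models are the Siegel moduli schemes.
The paramodular group of type $(1,d)$ acts on $\Dc_d$ through the subgroup of determinant $1$ in $\Gamma_d$ (see \cite{G-H}).
Passing to a common level prime to $p$, we see that the function field of the moduli space of $(1,d)$-polarized abelian surfaces
is a finite separable extension of $k(\Fd)$. So Corollary \ref{abelian} also follows from Theorem \ref{general}.

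\section{Wild obstruction}\label{sec:wild}

In this section we bound $\delta(w)$ by data on $\Xb$.
We use logarithmic fixed schemes, as in the ramification theory of Kato-Saito \cite{K-S}.

Let $g\neq1$ be an element of $G$.
The ideal of the fixed scheme of $g$ in $\Xb$ is locally generated by the functions $ga-a$, $a\in\Oc_{\Xb}$.
If a boundary component $D_i=\{q_i=0\}$ passes through a fixed point, then $gq_i/q_i$ is a unit there by \eqref{eqn:strict}.
The restriction of this unit to the fixed scheme does not depend on the choice of $q_i$, and equals $1$ away from $D_i$.

\begin{definition}
We let $Z_g\subsetneq\Xb$ be the closed subscheme of the fixed scheme of $g$ defined by the equations $gq_i/q_i=1$.
Its ideal sheaf on $\Xb$ is denoted by $I_g$.
\end{definition}

Let $w$ be a divisorial valuation of $k(Y)$ and $x$ the image of its center in $\Xb$.
For an ideal sheaf $I$ on $\Xb$ we write $w(I)$ for the minimum of $w$ on $\iota^*I_x$.
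If $g$ is in the wild inertia group of $w$, then $x\in Z_g$.

\begin{proposition}\label{prop:wild}
Assume that $G_d$ acts faithfully on $Y$. Let $P\subset G_d$ be the wild inertia group of $w$, and put
$\mu(w)=\max\{w(I_g)\mid g\in P,\ g\neq1\}$, with $\mu(w)=0$ if $P$ is trivial. Then
\begin{equation*}
\delta(w)\leq C_1(1+\mu(w)),\qquad C_1=(2n+1)|G|.
\end{equation*}
\end{proposition}

\begin{proof}
We may assume that $P$ is nontrivial and $\mu(w)$ is finite.
We first find, for each $g\neq1$ in $P$, an element $f_g\in\Oc_w$ with
\begin{equation}\label{eqn:displacement}
w(gf_g-f_g)\leq\mu(w)+1.
\end{equation}
If $w(I_g)$ is attained by a generator $ga-a$, we take $f_g=\iota^*a$.
If it is attained by $gq_i/q_i-1$, we take $f_g=t_v^{-m}\iota^*q_i$,
where $t_v\in k(\Fd)$ is a uniformizer of $v$ and $m$ is chosen so that $0\leq w(f_g)<1$.
Since $k$ is infinite, a general $k$-linear combination $f$ of the $f_g$ satisfies \eqref{eqn:displacement} for all $g\neq1$ in $P$ at once.

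Let $w_1$ be the restriction of $w$ to $k(Y)^P$. The ring $\Oc_w$ is the integral closure of $\Oc_{w_1}$ in $k(Y)$.
The element $f$ generates $k(Y)$ over $k(Y)^P$, and its minimal polynomial $\varphi$ has coefficients in $\Oc_{w_1}$. Put
\begin{equation*}
\theta=\varphi'(f)=\prod_{g\in P,\, g\neq1}(f-gf).
\end{equation*}
By Euler's formula for the dual basis, $\theta\Oc_w\subset\Oc_{w_1}[f]$ (\cite{Se} III, \S6).

Let $\Omega'=\Oc_w\otimes\Omega_{w_1}$, viewed as a lattice in $\Omega_{k(Y)/k}$.
Differentiating $\varphi(f)=0$ gives $\theta\,df\in\Omega'$.
Hence $dh\in\theta^{-1}\Omega'$ for every $h\in\Oc_{w_1}[f]$.
For arbitrary $h\in\Oc_w$ we obtain
\begin{equation*}
\theta\,dh=d(\theta h)-h\,d\theta\in\theta^{-1}\Omega'.
\end{equation*}
Thus $\bigwedge^n\Omega_w\subset\theta^{-2n}\bigwedge^n\Omega'$.
A uniformizer of $w$ divides one of $w_1$, so $\eta_w\in\theta^{-2n}\Oc_w\eta_{w_1}$.
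Since $w_1$ is tame over $v$, we can take $\eta_{w_1}=t_v^{-1}\omega_v$ as in \S\ref{sec:convention}. Therefore
\begin{equation*}
\delta(w)\leq1+2n\,w(\theta)\leq1+2n|P|(\mu(w)+1). \qedhere
\end{equation*}
\end{proof}

\section{Construction of modular form}\label{sec:form}

In this section we construct a form on a covering of $\Xb$ that vanishes to high order along the obstruction.
Neither the covering nor the form will depend on $d$.

\subsection{The covering}\label{ssec:covering}

Let $S$ be the set of lines in $\Lambda\otimes\Z_\ell$ spanned by a vector of unit norm.
It is a compact open subset of $\mathbb{P}(\Lambda\otimes\Z_\ell)$.
Let $S_b$ be its reduction modulo $\ell^b$.
We give $S$ the probability measure that induces the uniform measure on each $S_b$.
By Witt's theorem $\SO(\Lambda\otimes\Z_\ell)$ has finitely many orbits on $S$, and hence so does $H_1$.
The $H_1$-orbits are thus open, and there is $c_0>0$ such that
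\begin{equation}\label{eqn:orbit}
\text{every $H_1$-orbit in $S_b$ has at least $c_0|S_b|$ elements, for all $b$.}
\end{equation}

\begin{lemma}\label{lem:proportion}
Let $\Xi\subset H$ be a compact set not containing $1$.
The proportion of elements of $S_b$ fixed by $\gamma$ tends to $0$ as $b\to\infty$, uniformly for $\gamma\in\Xi$.
\end{lemma}

\begin{proof}
This proportion is the measure of $\{\lambda\in S\mid\gamma\lambda\equiv\lambda\bmod\ell^b\}$.
It is continuous in $\gamma$ and decreases to the measure of the set of lines fixed by $\gamma$.
Since $\Lambda$ has odd rank, $\gamma\neq1$ is not a scalar.
So its fixed lines lie in finitely many proper linear subspaces and have measure $0$.
The convergence is uniform by Dini's theorem.
\end{proof}

We define
\begin{equation*}
X_b=H_1\backslash(X(\ell^\infty)\times S_b).
\end{equation*}
This is a finite \'etale covering of $X$ of degree $|S_b|$, on which $G$ acts through the diagonal action of $H$.
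Its connected components correspond to the $H_1$-orbits in $S_b$.
Let $\pi:\Xb_b\to\Xb$ be the normalization of $\Xb$ in $X_b$.

Let $u$ be as in \S\ref{ssec:embedding}.
The lattice $u^\perp\otimes\Z_\ell$ has a unimodular summand of rank at least $5$, so it contains a line $\lambda_u\in S$.
This line is fixed by $j(\Gamma_d)$.
Hence the map $Y(\ell^\infty)\to X(\ell^\infty)\times\{\lambda_u\}$ descends to a $G_d$-equivariant lift $Y\to X_b$ of $\iota$.
By normality it extends to
\begin{equation*}
\iota_b:\Yb\to\Xb_b.
\end{equation*}

We describe $\pi$ locally. Let $x$ be a geometric point of $\Xb$, and $A$ the strict henselization at $x$.
Let $q_1,\dots,q_h$ be equations of the boundary components through $x$, and $q$ their product.
Let $A_\infty$ be obtained from $A$ by adjoining all $\ell$-power roots of the $q_i$, and put $T={\rm Aut}(A_\infty/A)=\Z_\ell(1)^h$.
Since $H_1$ is a pro-$\ell$ group, Abhyankar's lemma (\cite{SGA} XIII, \S5) gives a lift
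\begin{equation*}
\xi:\Spec A_\infty[1/q]\to X(\ell^\infty).
\end{equation*}
Suppose that $\tau$ is an automorphism of $\Spec A_\infty$ lying over an element $g\in G$ that fixes $x$.
Then $\xi\circ\tau=\rho(\tau)\xi$ for a unique $\rho(\tau)\in H$ over $g$.
The lifts of $\Spec A_\infty[1/q]\to X$ to $X_b$ are the classes $[\xi,\lambda]$ with $\lambda\in S_b$. Consequently
\begin{equation}\label{eqn:local}
\Xb_b\times_{\Xb}\Spec A=\bigsqcup_{\lambda\in\rho(T)\backslash S_b}\Spec A_\infty^{T_\lambda},
\end{equation}
where $T_\lambda\subset T$ is the stabilizer of $\lambda$.
Each ring $A_\infty^{T_\lambda}$ is local, and is free over $A$ with a basis of $[T:T_\lambda]$ monomials.
Thus $\pi$ is flat, and the points over $x$ correspond to the $\rho(T)$-orbits in $S_b$.

\subsection{The fixed sheets}\label{ssec:sheets}

We consider subschemes $Z\subset\Xb$ of two types.
For each geometric point $x$ of $Z$ we specify an automorphism $\tau_x$ of $\Spec A_\infty$.

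\begin{itemize}
\item[(I)] $Z=Z_g$ with $g\neq1$.
We let $\tau_x$ be the lift of $g$ that multiplies $q_i^{1/\ell^a}$ by the $\ell^a$-th root of $gq_i/q_i$ with residue $1$.
\item[(II)] $Z=Z_\nu=\bigcap_{\nu_i>0}D_i$, where $\nu=(\nu_i)\neq0$ is a family of nonnegative integers indexed by the boundary components.
We let $\tau_x=(\zeta^{\nu_i})_i\in T$, where $\zeta$ is a fixed generator of $\Z_\ell(1)$.
\end{itemize}

In both cases $\tau_x$ commutes with $T$. We put $\gamma_x=\rho(\tau_x)$.
The set of lines in $S_b$ fixed by $\gamma_x$ is then a union of $\rho(T)$-orbits.

\begin{definition}
We let $Z'\subset\pi^{-1}(Z)$ be the set of points whose orbit consists of lines fixed by $\gamma_x$.
We write $Z'_g$ or $Z'_\nu$ according to the type.
\end{definition}

This does not depend on the choice of $\xi$.
Over the interior, $Z'_g$ is just the fixed locus of $g$ on $X_b$.

\begin{lemma}\label{lem:sheets}
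$(1)$ The set $Z'$ is open and closed in $\pi^{-1}(Z)$.
With the induced scheme structure it is finite and flat over $Z$, and its degree at $x$ is the number of lines in $S_b$ fixed by $\gamma_x$.

$(2)$ For fixed $g$ or $\nu$, the elements $\gamma_x$ lie in a compact subset of $H$ not containing $1$.
\end{lemma}

\begin{proof}
(1) Let $x'\in Z$ be a generization of $x$, with rings $A'\subset A'_\infty$, and extend $A\to A'$ to $A_\infty\to A'_\infty$.
We claim that this map intertwines $\tau_x$ and $\tau_{x'}$.
In type (II) this holds because $\nu_i=0$ whenever $q_i$ becomes a unit at $x'$.
In type (I), $gq_i/q_i$ is congruent to $1$ modulo $I_g$.
As $\ell$ is invertible, the same is true of its chosen roots.
They therefore have residue $1$ at $x'$ as well, which is the claim.

It follows that over $\Spec A$ the set $Z'$ is the intersection of $\pi^{-1}(Z)$ with a union of summands of \eqref{eqn:local}.
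So $Z'$ is stable under specialization and generization in $\pi^{-1}(Z)$, and is a union of connected components.
The degree is read off from \eqref{eqn:local}.

(2) In type (I) we have $\gamma_x\in H\setminus H_1$.
In type (II), the proof of (1) shows that the conjugacy class of $\gamma_x$ is constant on each connected component of $Z_\nu$.
Conjugacy classes are compact, so it remains to see that $\gamma_x\neq1$.
The construction of $\gamma_x$ and its compatibility with generization are equally valid on the model of $\Xb$ over $W$.
Since $Z_\nu$ is smooth over $W$, we may take $x$ in characteristic $0$.
There the boundary components through $x$ correspond to the generators $\sigma_i$ of a cone of the decomposition,
and their local monodromies are the translations of a tube domain by the $\sigma_i$ (\cite{AMRT}).
Up to the choice of $\zeta$, the element $\gamma_x$ is conjugate to the translation by $\sum\nu_i\sigma_i\neq0$.
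\end{proof}

The next lemma shows that the obstruction on $Y$ is carried by these sheets.

\begin{lemma}\label{lem:center}
$(1)$ For $g\neq1$ in $G_d$ we have $\iota_b(Y^g)\subset Z'_g$.

Assume that $G_d$ acts faithfully on $Y$.
Let $w$ be a divisorial valuation of $k(Y)$ with ramification index $e$, and let $x\in\Xb$ and $y\in\Xb_b$ be the images of its center.

$(2)$ If $g\neq1$ is in the wild inertia group of $w$, then $y\in Z'_g$.

$(3)$ If $x\in\Delta_X$, then $y\in Z'_\nu$, where $\nu_i=e\,w(\Oc(-D_i))$.
\end{lemma}

\begin{proof}
Assertion (1) follows from the equivariance of $Y\to X_b$.
For the others, let $O$ be the strict henselization of $\Oc_w$, let $t$ be a uniformizer, and put $O_\infty=O[t^{1/\ell^\infty}]$.
Units of $O$ have $\ell$-power roots, so $A\to O$ extends to $A_\infty\to O_\infty$.

We define an automorphism $\tau$ of $O_\infty$.
In (2) it is the extension of $g$ that multiplies $t^{1/\ell^a}$ by the root of $gt/t$ with residue $1$.
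It then multiplies every nonzero element of $O_\infty$ by a unit with residue $1$.
In (3) it is the element $\zeta$ of ${\rm Aut}(O_\infty/O)=\Z_\ell(1)$; note that $\iota^*q_i$ is a unit times $t^{\nu_i}$.
In both cases $A_\infty\to O_\infty$ intertwines $\tau_x$ and $\tau$.

The restriction of $\iota_b$ to $\Spec O_\infty[1/t]$ has the form $[\xi,\lambda]$ for some $\lambda\in S_b$,
and $y$ corresponds to the orbit of $\lambda$.
Since $\iota_b$ is defined on $Y$ and is $G_d$-equivariant, composing with $\tau$ gives
$[\gamma_x\xi,\lambda]=[\gamma_x\xi,\gamma_x\lambda]$. Thus $\gamma_x\lambda=\lambda$.
\end{proof}

\subsection{Dimension count}\label{ssec:count}

\begin{lemma}\label{lem:count}
Let $Z_1,\dots,Z_a\subsetneq\Xb$ be closed subschemes and $C$ a positive integer.
There is $\varepsilon>0$ with the following property.
Let $\pi:X'\to\Xb$ be finite and flat of degree $D$ with $X'$ integral.
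Let $Z'_i$ be an open and closed subscheme of $\pi^{-1}(Z_i)$ whose degree over $Z_i$ is everywhere at most $\varepsilon D$.
Then for all large and divisible $m$ there is a nonzero section of $\pi^*\Lc^m$ that lies in $I_{Z'_i}^{Cm}\otimes\pi^*\Lc^m$ for every $i$.
\end{lemma}

\begin{proof}
Since $\Lc$ is big, some power of it contains a very ample line bundle $\mathcal{H}$. Hence
\begin{equation}\label{eqn:supply}
h^0(X',\pi^*\Lc^m)\geq c_1Dm^N
\end{equation}
for large and divisible $m$, where $c_1>0$ does not depend on $\pi$.

We count the conditions imposed by one $Z=Z_i$, with ideal $I$. There is a constant $c_2$ such that
\begin{equation}\label{eqn:graded}
h^0(I^j/I^{j+1}\otimes\Lc^m\otimes\mathcal{H}^h)\leq c_2(j+m+h)^{N-1}
\end{equation}
for $j,h\geq0$ and $m\geq1$.
Indeed, for large $j$ the sheaf $I^j/I^{j+1}$ is the direct image of $\Oc_E(j)$,
where $E$ is the exceptional divisor of the blow-up of $I$, a projective scheme of dimension $N-1$.
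The finitely many remaining sheaves have support of dimension at most $N-1$.

The sheaf $\mathcal{A}=\pi_*\Oc_{Z'}$ is locally free on $Z$. Let $h_0\leq\varepsilon D$ be its largest rank.
By flatness, $\pi_*(\Oc_{X'}/I_{Z'}^{Cm})$ has a filtration with quotients $\mathcal{A}\otimes I^j/I^{j+1}$, $0\leq j<Cm$.
The sheaves $I^j/I^{j+1}$ have only finitely many associated points in total, because their sum is a finitely generated $\Oc_Z$-algebra.
For some $h$ we can choose a homomorphism $\mathcal{A}\to(\mathcal{H}^h|_Z)^{\oplus h_0}$ that is injective on the fibers at these points.
It remains injective after tensoring with any $I^j/I^{j+1}$.
For $m\geq h$, \eqref{eqn:graded} now gives
\begin{equation*}
h^0(\pi^*\Lc^m\otimes\Oc_{X'}/I_{Z'}^{Cm})\leq\varepsilon D\cdot c_2\,C(C+2)^{N-1}m^N.
\end{equation*}
The sum of these bounds over $i$ is smaller than \eqref{eqn:supply} once $\varepsilon$ is small, independently of $\pi$.
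\end{proof}

\begin{proposition}\label{prop:form}
Let $C$ and $C'$ be positive integers. There is $b$ such that, for all large and divisible $m$,
we can find $\Phi\in H^0(\Xb_b,\pi^*\Lc^m)$ with the following properties.
It is nonzero on every component of $\Xb_b$, and it lies in the $Cm$-th power of the ideal of $Z'_g$ for every $g\neq1$,
and of $Z'_\nu$ for every $\nu$ with $\sum\nu_i\leq C'$.
\end{proposition}

\begin{proof}
Only finitely many $g$ and $\nu$ are involved. Let $\varepsilon$ be given by Lemma \ref{lem:count} for the corresponding subschemes.
By Lemmas \ref{lem:proportion} and \ref{lem:sheets}, we can choose $b$ so that each $Z'$ has degree at most $\varepsilon c_0|S_b|$ over $Z$.
By \eqref{eqn:orbit}, each component of $\Xb_b$ has degree at least $c_0|S_b|$ over $\Xb$.
We apply Lemma \ref{lem:count} to the components one by one.
\end{proof}

\section{Restriction}\label{sec:restriction}

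\subsection{Nonvanishing}\label{ssec:nonvanishing}

We have no information on the divisor of $\Phi$ beyond the imposed zeros.
The freedom in the choice of $u$ makes up for this.

\begin{proposition}\label{prop:nonvanishing}
Let $V\subsetneq\Xb$ be a closed subset.
For every sufficiently large $d$ prime to $p$, there is a primitive vector $u\in E_7$ of norm $-2d$ such that $\iota(\Yb)\not\subset V$.
\end{proposition}

\begin{proof}
Write $L_0=U\oplus M_0$. An isotropic vector of $U$ gives a $0$-dimensional cusp of $X$,
whose cone decomposition lies in $(M_0\oplus E_7)_\R$.
Choose a cone $\sigma$ of dimension $N$ in it, with generators $\sigma_1,\dots,\sigma_N$.
It defines a $W$-point $x_\sigma$ of $\Xb$, at which $N$ boundary components $\{q_i=0\}$ meet.
The completed local ring of the special fiber there is $k[[q_1,\dots,q_N]]$.

Let $f$ be a nonzero local function at this point vanishing on $V$, and expand it as $f=\sum_\alpha c_\alpha q^\alpha$.
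A vertex of the Newton polyhedron of $f$ gives a nonempty open cone $\mathcal{C}$ in the interior of $\sigma$ with the following property:
for $y=\sum y_i\sigma_i\in\mathcal{C}$, the function $\sum y_i\alpha_i$ takes its minimum on $\{\alpha\mid c_\alpha\neq0\}$ at exactly one exponent.
Let $\mathcal{C}'$ be the projection of $\mathcal{C}$ to $(E_7)_\R$. It is a nonempty open cone.

For every large $d$, the cone $\mathcal{C}'$ contains a primitive vector $u\in E_7$ of norm $-2d$.
This is the classical equidistribution of lattice points on ellipsoids (see \cite{Iw}, Chapter 11).
To recall the reason, $E_7$ splits off a hyperbolic plane at every prime,
so the number of primitive vectors of norm $-2d$ is at least a constant times $d^{5/2}$.
On the other hand, the sum of a nonconstant spherical harmonic over their directions is $O(d^{7/4})$,
by Hecke's bound for cusp forms and M\"obius inversion.

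Fix such a $u$. Then $(M_0\oplus\Z u)_\R$ meets $\mathcal{C}$ in a nonempty open subset.
So $\mathcal{C}$ contains a lattice point $y=\sum y'_j\sigma'_j$ in the interior of an $n$-dimensional cone $\sigma'$
of the decomposition for $Y$, where the $\sigma'_j$ are the generators of $\sigma'$.
By compatibility $\sigma'\subset\sigma$, say $\sigma'_j=\sum_ia_{ij}\sigma_i$.
Let $q'_j$ be equations of the boundary components of $\Yb$ at the $W$-point $x_{\sigma'}$.
Over $\C$, the map $\iota$ sends $x_{\sigma'}$ to $x_\sigma$, and $\iota^*q_i$ has order $a_{ij}$ along $\{q'_j=0\}$.
The first assertion then holds over $W$. Since $\iota(Y)\subset X$ over $W$, the divisor of $\iota^*q_i$ has no other component. Thus
\begin{equation*}
\iota^*q_i=(\text{unit})\cdot\prod_j(q'_j)^{a_{ij}}
\end{equation*}
near $x_{\sigma'}$, over $W$ and hence over $k$.

Consider the arc $\Spec k[[t]]\to\Yb$ given by $q'_j=t^{y'_j}$.
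Along it $\iota^*q_i$ has order $y_i$. By the choice of $\mathcal{C}$, exactly one term of $f$ has minimal order.
Therefore $\iota^*f\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{key} for fixed $p$}\label{ssec:fixed p}

We first prove Theorem \ref{key} with $d_0$ depending on $p$, allowing $p=0$.
Since $\Lc$ is big, there is a nonzero section $\Psi$ of $\Lc^{m_0}(-\Delta_X)$ for some $m_0>0$. We put
\begin{equation*}
C=12\,c\,C_1|G|,\qquad C'=Cm_0,
\end{equation*}
where $C_1$ is the constant in Proposition \ref{prop:wild}.
Choose $b$, $m$ and $\Phi$ as in Proposition \ref{prop:form}, with $m_0\mid m$.
For large $d$ prime to $p$, Proposition \ref{prop:nonvanishing} applied to $V=\pi({\rm div}\,\Phi)\cup{\rm div}\,\Psi$ gives a vector $u$ for which
\begin{equation*}
\Theta=\iota_b^*\Phi\cdot\iota^*\Psi^{m/m_0}\in H^0(\Yb,\iota^*\Lc^{2m})
\end{equation*}
is nonzero. By Lemma \ref{lem:center} (1), $\Theta$ vanishes on $Y^g$ for every $g\neq1$. Hence $G_d$ acts faithfully on $Y$.

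Let $w$ be a divisorial valuation centered in $B$. We claim that
\begin{equation}\label{eqn:two bounds}
w(\Theta)\geq Cm\,\mu(w)\qquad\text{and}\qquad w(\Theta)\geq Cm/|G|.
\end{equation}
The first inequality follows from Lemma \ref{lem:center} (2), because the ideal of $Z'_g$ is generated by $I_g$ near $Z'_g$.
For the second, recall that the positive values of $w$ are at least $1/|G|$.
So it holds whenever the center of $w$ maps into one of the subschemes $Z'$ of Proposition \ref{prop:form}.
By Lemma \ref{lem:center} this is the case if the center lies in some $Y^g$, or if it lies in $\Delta_Y=\iota^{-1}(\Delta_X)$ and $\sum\nu_i\leq C'$.
In the remaining case we have $\sum\nu_i>C'$.
Then $w(\iota^*\Psi)\geq C'/|G|$, and the factor $\iota^*\Psi^{m/m_0}$ gives the inequality.

Combining \eqref{eqn:two bounds} with Proposition \ref{prop:wild}, we get
\begin{equation*}
w(\Theta)\geq12\,c\,C_1m\cdot\max(1,\mu(w))\geq6\,c\,m\,\delta(w).
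\end{equation*}
By \eqref{eqn:pullback}, $s=\Theta^n$ is a nonzero element of $R_r$ with $r=2mN$. Since $N\leq3n$,
\begin{equation*}
\ord_w(s)\geq n\,w(\Theta)\geq c\,r\,\delta(w).
\end{equation*}
This is the required form. Note that we have proved slightly more:
the coefficient of $s$ with respect to a local generator of $\Oc(r(K_{\Yb}+\Delta_Y))$ already has value at least $c\,r\,\delta(w)$.

\subsection{Uniformity in $p$}\label{ssec:uniform}

Take $\ell=3$. Then $G$ depends only on $n$.
The finitely many primes dividing $3|G|$ are covered by \S\ref{ssec:fixed p}, where for $p=3$ we use $\ell=5$ instead.
It remains to find one bound that works for all $p\nmid3|G|$.

We apply \S\ref{ssec:fixed p} over $\C$, with $c|G|$ in place of $c$.
For $d\geq d_0$ this gives a vector $u$ and a nonzero section $s$ of $r(K_{\Yb}+\Delta_Y)$ over $\C$.
Take for $w$ the boundary divisors, and the exceptional divisors of the blow-ups of the components of the $Y^g$.
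By the last remark of \S\ref{ssec:fixed p}, the section $s$ vanishes to order at least $a=c|G|r$ along $\Delta_Y$ and along every $Y^g$, $g\neq1$.

Now let $p\nmid3|G|d$, and consider the models over $W$ for the same $u$ and the same cone decompositions.
These vanishing conditions are linear and defined over $W[1/p]$.
So they are satisfied on the generic fiber by a section $s$ over $W$ whose reduction is nonzero.
The components of $\Delta_Y$ form a relative normal crossing divisor,
and the fixed schemes $Y^g$ are smooth over $W$ because $p\nmid|G|$.
Hence the subschemes defined by the $a$-th powers of their ideals are flat over $W$.
The section $s$ therefore vanishes on them, and its reduction vanishes to order at least $a$ along $B$.

In particular $G_d$ acts faithfully on $Y$ over $k$, and $\ord_w(s)\geq a/|G|=cr$ for every $w$ centered in $B$.
All wild inertia groups are trivial, so $\delta(w)=1$.
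This completes the proof of Theorem \ref{key}, and with it the proofs of Theorems \ref{main} and \ref{general} and Corollary \ref{abelian}.

\begin{thebibliography}{99}

\bibitem{AMRT} Ash, A.; Mumford, D.; Rapoport, M.; Tai, Y.-S.
\textit{Smooth compactifications of locally symmetric varieties.} 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{Fr} Freitag, E.
\textit{Siegelsche Modulfunktionen.} Springer, 1983.

\bibitem{G-H} Gritsenko, V.; Hulek, K.
\textit{Minimal Siegel modular threefolds.} Math. Proc. Cambridge Philos. Soc. \textbf{123} (1998), 461--485.

\bibitem{G-H-S1} Gritsenko, V.; Hulek, K.; Sankaran, G. K.
\textit{The Kodaira dimension of the moduli of $K3$ surfaces.} Invent. Math. \textbf{169} (2007), 519--567.

\bibitem{G-H-S2} Gritsenko, V.; Hulek, K.; Sankaran, G. K.
\textit{The Hirzebruch-Mumford volume for the orthogonal group and applications.} Doc. Math. \textbf{12} (2007), 215--241.

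\bibitem{G-H-S3} Gritsenko, V.; Hulek, K.; Sankaran, G. K.
\textit{Hirzebruch-Mumford proportionality and locally symmetric varieties of orthogonal type.} Doc. Math. \textbf{13} (2008), 1--19.

\bibitem{SGA} Grothendieck, A.
\textit{Rev\^etements \'etales et groupe fondamental (SGA 1).} Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem{I-K} Ito, K.; Ito, T.; Koshikawa, T.
\textit{CM liftings of $K3$ surfaces over finite fields and their applications to the Tate conjecture.} Forum Math. Sigma \textbf{9} (2021), e29.

\bibitem{Iw} Iwaniec, H.
\textit{Topics in classical automorphic forms.} Amer. Math. Soc., 1997.

\bibitem{K-S} Kato, K.; Saito, T.
\textit{Ramification theory for varieties over a perfect field.} Ann. of Math. \textbf{168} (2008), 33--96.

\bibitem{K-M} Kim, W.; Madapusi Pera, K.
\textit{$2$-adic integral canonical models.} Forum Math. Sigma \textbf{4} (2016), e28.

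\bibitem{Ki} Kisin, M.
\textit{Integral models for Shimura varieties of abelian type.} J. Amer. Math. Soc. \textbf{23} (2010), 967--1012.

\bibitem{Ko} Kond\=o, S.
\textit{On the Kodaira dimension of the moduli space of $K3$ surfaces.} Compositio Math. \textbf{89} (1993), 251--299.

\bibitem{Lu} Luo, Z.
\textit{Kodaira dimension of algebraic function fields.} Amer. J. Math. \textbf{109} (1987), 669--693.

\bibitem{Ma} Ma, S.
\textit{On the Kodaira dimension of orthogonal modular varieties.} Invent. Math. \textbf{212} (2018), 859--911.

\bibitem{MP1} Madapusi Pera, K.
\textit{The Tate conjecture for $K3$ surfaces in odd characteristic.} Invent. Math. \textbf{201} (2015), 625--668.

\bibitem{MP2} Madapusi Pera, K.
\textit{Integral canonical models for Spin Shimura varieties.} Compos. Math. \textbf{152} (2016), 769--824.

\bibitem{MP3} Madapusi Pera, K.
\textit{Toroidal compactifications of integral models of Shimura varieties of Hodge type.} Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019), 393--514.

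\bibitem{Mu1} Mumford, D.
\textit{Hirzebruch's proportionality theorem in the non-compact case.} Invent. Math. \textbf{42} (1977), 239--272.

\bibitem{Mu2} Mumford, D.
\textit{On the Kodaira dimension of the Siegel modular variety.} Lecture Notes in Math. \textbf{997}, 348--375, Springer, 1983.

\bibitem{Ri} Rizov, J.
\textit{Moduli stacks of polarized $K3$ surfaces in mixed characteristic.} Serdica Math. J. \textbf{32} (2006), 131--178.

\bibitem{Se} Serre, J.-P.
\textit{Local fields.} Springer, 1979.

\bibitem{Sh} She, Y.
\textit{The unpolarized Shafarevich conjecture for $K3$ surfaces.} arXiv:1705.09038.

\bibitem{Ta} Tai, Y.-S.
\textit{On the Kodaira dimension of the moduli space of abelian varieties.} Invent. Math. \textbf{68} (1982), 425--439.

\bibitem{Z-S} Zariski, O.; Samuel, P.
\textit{Commutative algebra, Vol. II.} Van Nostrand, 1960.

\end{thebibliography}

\end{document}
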